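\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rg}{\Gamma(m,\ell,d)}
\newcommand{\eps}{\epsilon}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The rank of a random group]
{The rank of a random group\\ and the collapse of its subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{random group, collapse, threshold, rank, free subgroup}
\subjclass[2020]{Primary: 20P05; secondary: 20F05, 20F67, 20E07}

\begin{abstract}
The random group $\rg$ has $m$ generators and $(2m-1)^{d\ell}$ random
relators of length $\ell$. We show that at every density $0<d<1/2$ its
rank is, with probability tending to one, the least integer $\kappa$ for
which $2\kappa-1\ge(2m-1)^{1-d}$, and that all its subgroups of smaller
rank are free. More generally, for each fixed $K$, every subgroup
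generated by $K$ elements is either free or of index at most two.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on a set $S=\{a_1,\dots,a_m\}$, where $m\ge2$,
and put $q=2m-1$. Gromov's \textit{random group at density $d$} is the
group $\Gamma=\rg=\langle S\mid R\rangle$, where $R$ consists of
$\lfloor q^{d\ell}\rfloor$ cyclically reduced words of length $\ell$,
chosen uniformly and independently. We keep $m$ and $d$ fixed, and say
that a property holds \textit{asymptotically almost surely} (a.a.s.) if
its probability tends to $1$ as $\ell\to\infty$. The \textit{rank} of a
group is the least size of a generating set. By $\Gamma^+$ we denote the
subgroup of $\Gamma$ represented by the words of even length. It has
index two when $\ell$ is even, and is equal to $\Gamma$ when $\ell$ is odd.

The basic event in the evolution of a random group is its collapse.
By the theorem of Gromov~\cite{Gr} and Ollivier~\cite{O04}, a.a.s.\
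$\Gamma$ is infinite and hyperbolic if $d<1/2$, and has at most two
elements if $d>1/2$. For the random triangular group $\Gamma(n,p)$, which
has $n$ generators and contains each cyclically reduced relator of length
three with probability $p$, the collapse occurs at $p=n^{-3/2+o(1)}$
(\.Zuk~\cite{Z}), and Antoniuk, Friedgut and {\L}uczak~\cite{AFL} proved
that its threshold is sharp. Here we ask what happens before the
collapse. How many elements are needed to generate the group, and which
subgroups can be generated by few elements? The first question is among
the problems in Ollivier's survey~\cite[Chapter~IV]{O05}.

When the number of relators is fixed, the answers are classical.
Arzhantseva and Ol'shanskii~\cite{AO} showed that generically all
$(m-1)$-generated subgroups are free, so the rank is $m$.
Arzhantseva~\cite{A} showed that all subgroups of bounded rank and
infinite index are free. The first of these results was extended to small
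positive densities by Kapovich and Schupp~\cite{KS} and by
Tsai~\cite{T1}, whose bound on $d$ is of order $1/(m^2\log m)$. At large
densities it is false. Tsai~\cite{T2} discovered that, for $k<m$ and
$d<1/2$, the letters $a_1,\dots,a_k$ generate a free group if
$2k-1<q^{1-d}$, but generate all of $\Gamma$ if $2k-1>q^{1-d}$. This
bounds the rank from above. A matching lower bound has to deal with
generators of arbitrary length, chosen after the relators are known. Our
first result gives such a bound at all densities.

\begin{theorem}\label{th:rank}
Let $m\ge2$, $0<d<1/2$, and
\[
\kappa=\bigg\lceil\frac{(2m-1)^{1-d}+1}{2}\bigg\rceil .
\]
Then a.a.s.\ the rank of $\rg$ is equal to $\kappa$, and every subgroup
generated by fewer than $\kappa$ elements is free.
\end{theorem}

Thus the rank drops by exactly one at each of the densities
$1-\log_q(2k-1)$ lying in $(0,1/2)$, and decreases from $m$ to about
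$\sqrt{m/2}$ before the group collapses. Theorem~\ref{th:rank} comes from
a description of all subgroups of bounded rank, which is our main result.

\begin{theorem}\label{th:main}
Let $m\ge2$, $0<d<1/2$ and $K\ge1$ be fixed. Then a.a.s.\ the following
hold for $\Gamma=\rg$.
\begin{enumerate}
\item[(i)] Every subgroup generated by at most $K$ elements is either
free and quasiconvex, or equal to $\Gamma$ or $\Gamma^+$.
\item[(ii)] Every generating $K$-tuple of $\Gamma$ is Nielsen equivalent
to a tuple of words of length at most $B=B(m,d,K)$. In particular, the
number of Nielsen classes of such tuples is bounded independently
of~$\ell$.
\end{enumerate}
\end{theorem}

The two cases in (i) are separated by growth. Recall~\cite{St} that a
finitely generated subgroup of $F$ is represented by its
\textit{Stallings graph}. This is a finite connected graph with a base
vertex and with edges labelled by $S$. Its reduced (i.e.\
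non-backtracking) paths have reduced labels, and only the base vertex may
have degree one. For a finite graph $\Theta$, let $N_n(\Theta)$ be the
largest number of reduced paths of length $n$ which start at one vertex.
This sequence is submultiplicative, and we call $\lim N_n(\Theta)^{1/n}$
the \textit{growth rate} of $\Theta$. A graph, or the subgroup it
represents, is \textit{thin} if its growth rate is less than $q^{1-d}$,
and \textit{thick} otherwise.

\begin{theorem}\label{th:thick}
For fixed $m$, $d$, $K$ as above, a.a.s.\ the image in $\Gamma$ of every
thick subgroup of $F$ of rank at most $K$ contains $\Gamma^+$.
\end{theorem}

Let $G$ be a free group. A \textit{lift} of a homomorphism
$\psi\colon G\to\Gamma$ is a homomorphism $\phi\colon G\to F$ which
induces $\psi$. We call $\psi$ \textit{thin} if each of its lifts is
injective and has thin image.

\begin{theorem}\label{th:thin}
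For fixed $m$, $d$, $K$ as above, a.a.s.\ every thin homomorphism from a
free group of rank at most $K$ to $\Gamma$ is injective and has
quasiconvex image.
\end{theorem}

The same argument shows that in the triangular model the rank stays
unbounded all the way up to the critical exponent.

\begin{theorem}\label{th:tri}
Let $\eps>0$ and $K$ be fixed, and let $p\le n^{-3/2-\eps}$. Then a.a.s.\
every subgroup of $\Gamma(n,p)$ generated by at most $K$ elements is free.
\end{theorem}

The paper is organized as follows. Section~2 contains the short proof of
Theorem~\ref{th:thick}, which extends Tsai's observation that a relator
lying almost entirely in a subgroup forces its remaining part into that
subgroup. Theorem~\ref{th:thin} is proved in Section~3. The small
cancellation arguments of \cite{AO,A,KS} are not available at large
densities. Instead we show that any bounded family of relators has many
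subwords which occur in it only once. By rerouting paths around well
chosen subwords of this kind, we turn a relation in $\Gamma$ into a
relation in $F$, and keep control of the lengths. Solutions of a fixed
system of equations have been lifted from $\Gamma$ to $F$ in work on the
first order theory of random groups, see Kharlampovich and
Sklinos~\cite{KhS} and Massalha~\cite{M}. For us the control of lengths
is essential, because it leads to quasiconvexity and so excludes
relations of unbounded size. Long generators are then handled by a
geometric Nielsen argument in the spirit of Kapovich and
Weidmann~\cite{KW}. The remaining theorems are deduced in Section~4.

\section{Proof of Theorem~\ref{th:thick}}

The \textit{nodes} of a Stallings graph are its base vertex and its
vertices of degree at least three. They divide the graph into
\textit{arcs}. A Stallings graph of rank at most $K$ has at most $3K$
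arcs. The following lemma says that thickness has a witness of bounded
size, and that thin graphs are uniformly thin.

\begin{lemma}\label{lem:gap}
There are constants $b$, $n_0$ and $0<\gamma<1/2-d$, depending only on
$m$, $d$ and $K$, such that every Stallings graph $\Theta$ of rank at most
$K$ either contains a connected thick subgraph with at most $b$ edges, or
satisfies
\[
N_n(\Theta)\le q^{(1-d-2\gamma)n}\quad\text{for all }n\ge n_0 .
\]
\end{lemma}

\begin{proof}
It suffices to find $b$ such that every $\Theta$ without such a subgraph
has $N_b(\Theta)<q^{(1-d)b}$. Indeed, $N_b$ is an integer and
$N_n\le N_b^{\lceil n/b\rceil}$, so $\gamma$ and $n_0$ can then be chosen
independently of $\Theta$.

Suppose that for each $b$ there is a counterexample $\Theta_b$. After
passing to a subsequence, all $\Theta_b$ are subdivisions of one graph,
and each arc either has constant length or has length tending to
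infinity. Let $\Theta_*$ be the union of the nodes and the arcs of
constant length. No component of $\Theta_*$ is thick, so
$N_n(\Theta_*)\le C\lambda^n$ for some $C$ and $1\le\lambda<q^{1-d}$.
A reduced path of length $b$ in $\Theta_b$ enters the other arcs $o(b)$
times. Given its starting point, it is determined by the times at which
it enters them, the oriented arcs it enters, and its pieces in
$\Theta_*$. Hence $N_b(\Theta_b)\le\lambda^be^{o(b)}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:thick}]
The subgroup $\Gamma^+$ is normal, and there are finitely many labelled
graphs with at most $b$ edges. So, by Lemma~\ref{lem:gap}, it is enough
to consider one fixed connected thick graph $\Theta$, with any convenient
base vertex $v$. We may assume that $\Theta$ has no vertices of degree
one. Let $H\le\Gamma$ be the image of $\pi_1(\Theta,v)$, and let
$\lambda>1$ be the growth rate of $\Theta$.

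Since $\Theta$ is not a cycle, its non-backtracking matrix is
irreducible. Let $P$ be the period of this matrix. Fix a reduced path
$e'e$ of length two with middle vertex $v$, and let $za$ be its label. By
the Perron--Frobenius theorem, for large $n$ divisible by $P$ there are at
least $c\lambda^n$ reduced loops of length $n$ which begin with $e$ and
end with $e'$, where $c>0$. Call their labels \textit{admissible}.

Suppose first that $\lambda>q^{1-d}$. Let $g$ be a reduced word which
begins with $a$ and ends with $z$, such that $|g|\le P+10$ and
$|g|\equiv\ell\pmod P$. For every admissible $h$ the word $hg$ is
cyclically reduced. There are at most $2q^\ell$ cyclically reduced words
of length $\ell$, so the probability that $R$ contains no word $hg$ is at
most $\exp(-c'\lambda^\ell q^{(d-1)\ell})\to0$. Hence a.a.s.\ $H$
contains all such words $g$.

Let $u,u'$ be reduced words of the same length, at most two, which do not
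begin with $a^{-1}$. We can choose $w$ so that both $auw$ and $au'w$ are
among the words $g$. Therefore $H'u=H'u'$, where $H'=a^{-1}Ha$. Denote
this coset by $C_1$ for words of length one, and by $C_2$ for words of
length two. For a letter $x\ne a^{\pm1}$ we get
\[
C_2=H'xa^{-1}=C_1a^{-1}=H'aa^{-1}=H'.
\]
Given any letter $y$, choose a letter $x\notin\{a^{-1},y^{-1}\}$. Then
$C_1y=H'xy=H'$. Thus $H'y^{-1}y'=C_1y'=H'$ for all letters $y,y'$. So
$H'$, and with it $H$, contains $\Gamma^+$.

Now suppose that $\lambda=q^{1-d}$. Then $\Theta$ is not $2m$-regular, so
we can choose $v$ and a letter $x$ such that no edge labelled $x$ leaves
$v$. Let $j$ be large and fixed, and let $j\le j'<j+P$ with
$j'\equiv\ell\pmod P$. Consider the words $hg$ of length $\ell$ in which
$h$ is admissible and $g=xux^{-1}$ is a reduced word of length $j'$. They
are cyclically reduced, and there are at least
$c'\lambda^{\ell-j'}q^{j'}\ge c'q^{(1-d)\ell+dj}$ of them. So $R$ contains
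one of them with probability at least $1-\exp(-c''q^{dj})$, where $c''>0$
does not depend on $j$. In this case $g\in H$. The Stallings graph of
$\langle\pi_1(\Theta,v),g\rangle$ has no vertices of degree one and
properly contains $\Theta$. By the Perron--Frobenius theorem its growth
rate exceeds $\lambda$. For fixed $j$ there are finitely many such graphs,
and the first case applies to all of them. It remains to let
$j\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{th:thin}}

Let $\gamma$ be given by Lemma~\ref{lem:gap}, and put
$W=2\lfloor\sqrt\ell\rfloor+1$. A \textit{window} is a word of length $W$.
Each of the $\ell$ positions of a relator, read cyclically, is the middle
of one window. A window is \textit{private} in a family $U\subseteq R$ if
it and its inverse occur altogether exactly once in the relators of $U$.

Let $\Theta$ be a Stallings graph. A window is \textit{nodal} for $\Theta$
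if it labels a reduced path which has a node as an interior vertex. An
edge is \textit{inner} if it is the middle edge of a subpath of length $W$
of an arc. The label of this subpath is the \textit{window of the edge}.
Thus a window read along a reduced path is either nodal, or it is the
window of its middle edge.

\begin{lemma}\label{lem:private}
Let $N$ be fixed. Then a.a.s., for every $U\subseteq R$ with $|U|\le N$
and every thin Stallings graph $\Theta$ of rank at most $K$, at least
$\gamma\ell|U|$ positions in $U$ carry a window which is private in $U$
and not nodal for $\Theta$.
\end{lemma}

\begin{proof}
The set $\mathcal N$ of nodal windows is determined by the
$W$-neighbourhood of the nodes, which is a labelled graph with $O(W)$
edges. So there are $e^{o(\ell)}$ possibilities for $\mathcal N$, and by
Lemma~\ref{lem:gap} we have $|\mathcal N|\le q^{(1-d-\gamma)W}$ for
large $\ell$. Fix $\mathcal N$ and $1\le j\le N$. We count the $j$-tuples
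of cyclically reduced words for which the assertion fails.

Order the $\ell j$ windows of such a tuple by the word they lie in, and
then by the place where they start. Give a window the weight $1-d-\gamma$
if it belongs to $\mathcal N$. Give any other window the weight $0$ if it
or its inverse occurs earlier, and the weight $1$ if not. A non-nodal
window which is not private has average weight at most $1/2<1-d-\gamma$
per occurrence. Hence the total weight is at most
\[
(1-d-\gamma)\ell j+\tfrac12\gamma\ell j=(1-d-\gamma/2)\ell j .
\]
For some residue class modulo $W$, the windows which start in this class
carry at most a $1/W$ fraction of the weight. Those of them which do not
run over the end of their word are disjoint, and cover all but at most
$2Wj$ letters.

We describe the tuple by giving the residue, the uncovered letters, and
these windows together with their weights. A nodal window has at most
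$q^{(1-d-\gamma)W}$ possible values, and a window of weight $1$ has at most
$2q^W$. A window of weight $0$ is given by the place and the direction of
an earlier occurrence, for which there are at most $2\ell j$ choices. From
these data the letters can be recovered from left to right. (An
overlapping earlier occurrence is copied letter by letter, and inside a
reduced word a window cannot overlap its inverse.) So there are at most
$q^{(1-d-\gamma/2)\ell j+o(\ell)}$ bad tuples.

There are at least $q^\ell$ cyclically reduced words of length $\ell$, and
at most $q^{d\ell j}$ ways to choose $j$ relators. The probability that the
assertion fails is therefore at most
$\sum_{j\le N}q^{-\gamma\ell j/2+o(\ell)}\to0$.
\end{proof}

We also use the following facts, due to Gromov and Ollivier
(see~\cite{O05,O07}). A.a.s.\ the presentation $\langle S\mid R\rangle$ is
aspherical, every reduced van Kampen diagram $D$ with $|D|$ faces satisfies
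\begin{equation}\label{eq:iso}
|\partial D|\ge(1/2-d)\,\ell\,|D|,
\end{equation}
and the Cayley graph of $\Gamma$ is $\delta$-hyperbolic with
$\delta=4\ell/(1-2d)$. We write $\dist$ for the distance in the Cayley
graph, and $(y|z)_x$ for the Gromov product at $x$. We shall need a
standard property of broken geodesics (see~\cite[Chapter~5]{GH}).
\begin{enumerate}
\item[(B)] Suppose that $(x_{i-1}|x_{i+1})_{x_i}\le A$ and
$\dist(x_i,x_{i+1})\ge100(A+\delta)$ for all $i$. Then
$\dist(x_0,x_n)\ge\frac12\sum_i\dist(x_i,x_{i+1})$, and the broken geodesic
$x_0x_1\dots x_n$ is at Hausdorff distance at most $100(A+\delta)$ from
any geodesic $[x_0,x_n]$.
\end{enumerate}

The rest of the proof is deterministic. Lemma~\ref{lem:private} remains
true if $N=N(\ell)$ tends to infinity slowly enough. If
Theorem~\ref{th:thin} were false, there would be a sequence of
presentations with $\ell\to\infty$ which have all the above properties but
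violate its conclusion. We fix such a sequence and a non-principal
ultrafilter on its index set. From now on all objects depend on $\ell$,
constants do not, and all statements are made for almost all $\ell$ with
respect to the ultrafilter. Thus every non-negative quantity is either
$o(\ell)$ or at least $c\ell$ for some constant $c>0$. Likewise, it is
either $O(\ell)$ or larger than every constant multiple of $\ell$; in the
latter case we write $\gg\ell$. An estimate proved for every sequence of
objects of a given kind holds for all of them at once, since we can choose
a worst one for each $\ell$.

Consider a diagram $D$ of minimal area whose boundary word has length
$O(\ell)$ and is a concatenation of at most four reduced words. The
vertices where these words meet are the \textit{corners} of $D$. The
diagram is reduced, and by \eqref{eq:iso} it has $O(1)$ faces. Only a
corner can have degree one. Let the \textit{nodes} of $D$ be the corners
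and the vertices of degree at least three. By Euler's formula there are
$O(1)$ nodes and arcs. Inner edges of $D$ and their windows are defined as
before. A window is \textit{exceptional} for $D$ if it is read along the
boundary of a face, or along $\partial D$, with a middle edge which is not
inner. There are $O(W)=o(\ell)$ exceptional windows.

The next lemma is our main tool. The point is that its constant depends
on $v$, but not on the size of the relation.

\begin{lemma}\label{lem:lift}
For every $v\ge1$ there is a constant $C(v)$ with the following property.
Let $\Xi$ be the disjoint union of a thin Stallings graph $\Theta$ of rank
at most $K$ and at most three segments labelled by reduced words. Let
$E_0$ and $E_1$ be sets of edges of $\Xi$ with $|E_0|=o(\ell)$ and
$|E_1|\le v\ell$. Let $\pi_1,\dots,\pi_t$, where $t\le4$, be reduced paths
in $\Xi$ of length $O(\ell)$, the product of whose labels is trivial in
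$\Gamma$. Then the edges of $\Xi$ can be given new labels $\rho(e)\in F$ so
that
\begin{enumerate}
\item[(i)] the new label of each edge equals the old one in $\Gamma$, and
the labels on $E_0$ are unchanged;
\item[(ii)] $\sum_{e\in E_1}|\rho(e)|\le C(v)\ell$;
\item[(iii)] $\rho(\pi_1)\cdots\rho(\pi_t)=1$ in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard each segment as an arc. Let $D$ be a minimal diagram for the
concatenation of the labels of the $\pi_i$, and let $U$ be the set of
relators used in $D$. Call a window and its inverse \textit{forbidden} if
it is nodal for $\Theta$, or exceptional for $D$, or the window of an edge
which lies in $E_0$ or among the first or the last $W$ edges of some
$\pi_i$. All but $o(\ell)$ of the forbidden windows are nodal. So, by
Lemma~\ref{lem:private}, every $U'\subseteq U$ has at least
$\gamma\ell|U'|/2$ private windows which are not forbidden.

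We remove the relators of $U$ one at a time. At step $i$, let $U_i$ be the
set of relators which remain. We choose a window $w_i$ which is private in
$U_i$ and not forbidden, and remove the relator $r_i$ containing it. Put
$N_0=\lceil2v/\gamma\rceil$. As long as $|U_i|>N_0$, there are more than
$v\ell$ candidates, and we choose one which is not, up to inversion, the
window of an edge of $E_1$. Let $U_*$ be the set of at most $N_0$ relators
left after these steps. The edges of $E_1$ and the positions in $U_*$
number at most $(v+N_0)\ell$. So in each later step we can choose $w_i$
which occurs there, up to inversion, at most $M=2(v+N_0)/\gamma$ times.

Define a map $\chi$ from windows to $F$, with
$\chi(w^{-1})=\chi(w)^{-1}$, as follows. If $w$ is none of the
$w_i^{\pm1}$, then $\chi(w)$ is the middle letter of $w$. The value
$\chi(w_i)$ is determined by the condition that the product of the values
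of $\chi$ on the consecutive windows of $r_i$ is trivial in $F$. The
relator $r_i$ contains $w_i$ exactly once, and contains no $w_j^{\pm1}$
with $j<i$. So these conditions can be solved one by one, starting from
the last. By induction, each $\chi(w)$ equals the middle letter of $w$ in
$\Gamma$. Moreover, for $r_i\in U_*$ we have
$|\chi(w_i)|\le\ell+M\sum_{j>i}|\chi(w_j)|$, and hence
$|\chi(w_i)|\le(M+1)^{N_0}\ell$.

Give each inner edge of $\Xi$ and of $D$ the label $\chi(w)$, where $w$ is
its window, and leave the other labels as they are. This defines $\rho$,
and (i) is clear. No window chosen before we reached $U_*$ occurs on
$E_1$, so (ii) holds with $C(v)=v+N_0M(M+1)^{N_0}$.

Exceptional windows are forbidden. Therefore, at every position on the
boundary of a face or on $\partial D$, the new label is the value of $\chi$
on the window read there. So the boundary of each face has trivial label
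in $F$, and the same follows for $\partial D$. It remains to compare a
position on $\partial D$ with the corresponding edge $e$ of some $\pi_i$.
If the window at this position lies within $\pi_i$, then either it is the
window of $e$, and both edges get the same label, or $e$ is not inner, the
window is nodal, and neither label changes. If the window passes from one
path to the next, then it is exceptional and $e$ is within distance $W$ of
an end of $\pi_i$, so again neither label changes. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:tube}
For every $C$ there is $C'$ such that the following holds. If
$g\in\Gamma\setminus\{1\}$ moves each of two vertices $x,y$ by at most
$C\ell$, and $\dist(x,y)=O(\ell)$, then
$\dist(y,\langle g\rangle x)\le C'\ell$.
\end{lemma}

\begin{proof}
Let $\alpha$, $\beta$ and $u$ be geodesic words for $x^{-1}gx$, $y^{-1}gy$
and $x^{-1}y$. Apply Lemma~\ref{lem:lift} to the relation
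$\alpha u\beta^{-1}u^{-1}$, with $\Theta$ a point and with $E_1$ the set of
edges of $\alpha$ and $\beta$. We obtain
$\rho(\alpha)\rho(u)=\rho(u)\rho(\beta)$ in $F$, where $\rho(\alpha)\ne1$
and $|\rho(\alpha)|+|\rho(\beta)|\le C_1\ell$, with $C_1$ depending only on
$C$. In a free group this implies that $\rho(u)=z^nu_0$, where $z$ is the
root of $\rho(\alpha)$ and $|u_0|\le C_1\ell$. Hence
$\rho(u)=\rho(\alpha)^ju_1$ with $|u_1|\le2C_1\ell$, and so $y=g^jxu_1$.
\end{proof}

We also need a fact about folding. It is a relative form of the
quasi-symmetry of the Lipschitz metric on the thick part of Outer space,
due to Handel and Mosher (see~\cite{AB}). We give a direct proof.

\begin{lemma}\label{lem:fold}
Let $\Delta$ be a connected graph with at most $C\ell$ edges, labelled by
letters, such that the induced map $\pi_1(\Delta)\to F$ is injective. Let
$\Delta_0$ be a subgraph in which reduced paths have reduced labels.
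Suppose that the label of every essential loop which is not freely
homotopic into $\Delta_0$ has cyclically reduced length at least $c\ell$.
Then the label of every reduced path $\pi$ in $\Delta$ has reduced length
at least $e^{-5C/c}|\pi|-4C\ell$.
\end{lemma}

\begin{proof}
Perform Stallings folds as long as possible. There are at most $C\ell$ of
them, and by injectivity each is a homotopy equivalence. So a fold
identifies two edges $e_1,e_2$ with a common initial vertex and distinct
terminal vertices. It shortens a reduced path, or a cyclically reduced
loop, by exactly $2$ for each \textit{passage}, that is, for each subpath
$\bar e_1e_2$ or $\bar e_2e_1$.

View a reduced path of length $n$ as a walk in the directed graph whose
vertices are the oriented edges and whose arrows are the reduced paths of
length two. The walk decomposes into simple cycles and one simple path,
and each of them contains at most two passages. A cycle which contains a
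passage is a cyclically reduced loop which is shortened by the fold. It is
not homotopic into the image of $\Delta_0$, because such loops have
cyclically reduced labels at every stage. So its length is at least
$c\ell$. Hence there are at most $2n/(c\ell)+2$ passages, and after the
fold the path has length at least $(1-4/(c\ell))n-4$. The lemma follows
by iteration.
\end{proof}

Call a lift \textit{short} if the Stallings graph of its image has
$O(\ell)$ edges. We first prove Theorem~\ref{th:thin} when such a lift
exists.

\begin{lemma}\label{lem:short}
Let $G$ be free of rank at most $K$, and let $\psi\colon G\to\Gamma$ be a
thin homomorphism which has a short lift. Then $\psi$ is injective and its
image is $O(\ell)$-quasiconvex.
\end{lemma}

\begin{proof}
We choose a lift which cannot be much improved, and show that reduced
paths in its graph are quasigeodesics.

\smallskip\noindent\textit{Step 1: the choice of a lift.}
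Let $\phi$ be a short lift with graph $\Theta$, so that $G$ is identified
with $\pi_1(\Theta)$. Let $\Theta_0$ be the union of the arcs of length
$o(\ell)$. The non-trivial fundamental groups of the components of
$\Theta_0$, taken up to conjugacy, form a free factor system $\FF(\phi)$ of
$G$. Write $\FF\le\FF'$ if each member of $\FF$ is conjugate into a member
of $\FF'$. By the Kurosh theorem, the sum of the numbers
$2\operatorname{rank}A-1$ over the members $A$ is strictly increasing in
this order, and it is less than $2K$. So we can fix a short lift $\phi$ for
which $\FF(\phi)$ is maximal. Let its graph $\Theta$ have at most $v\ell$
edges, where $v\ge1$. Below, constants may depend on $\phi$.

Maximality has the following consequence.
\begin{enumerate}
\item[($*$)] For every $C$ there is $c>0$ with this property. Let $\phi'$
be a lift whose graph has at most $C\ell$ edges and which agrees with
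$\phi$, up to conjugation, on each member of $\FF(\phi)$. If $g\ne1$ is not
conjugate into a member of $\FF(\phi)$, then $\phi'(g)$ has cyclically
reduced length at least $c\ell$.
\end{enumerate}
Indeed, for each $\ell$ choose $\phi'$ and $g$ which minimize this length,
and let $\Theta'$ be the graph of $\phi'$. The core of each component of
$\Theta_0$ immerses into $\Theta'$. Its image has $o(\ell)$ edges and no
vertices of degree one, so it lies in $\Theta'_0$. Thus
$\FF(\phi)\le\FF(\phi')$, and the two systems are equal. The loop of $g$ in
$\Theta'$ therefore crosses an arc outside $\Theta_0'$, and its length is
not $o(\ell)$.

\smallskip\noindent\textit{Step 2: long paths have distant ends.}
We draw paths of $\Theta$ in the Cayley graph by following their labels.
We claim that for every $C$ there is a constant $f(C)$ such that each
reduced path $\pi$ in $\Theta$ of length $O(\ell)$, whose ends are at
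distance at most $C\ell$ in $\Gamma$, satisfies
\begin{equation}\label{eq:proper}
|\pi|\le f(C)\ell .
\end{equation}
Let $\sigma$ be a geodesic joining the ends of $\pi$. Apply
Lemma~\ref{lem:lift} to the relation $\pi\sigma^{-1}$, where $E_0$ consists
of the edges of $\Theta_0$, and $E_1$ of all edges of $\Theta$ and
$\sigma$. The new labels have total length at most $C_1\ell$, where $C_1$
depends only on $v$ and $C$. None of them is trivial, since by
\eqref{eq:iso} no generator is trivial in $\Gamma$. Subdivide $\Theta$
according to the new labels, and call the resulting graph $\Delta$. It
defines another lift $\phi'$ of $\psi$, which is injective because $\psi$
is thin. The labels on $\Theta_0$ are unchanged, so ($*$) applies to
$\phi'$, and Lemma~\ref{lem:fold} applies to $\Delta$ with
$\Delta_0=\Theta_0$. As $\rho(\pi)=\rho(\sigma)$ in $F$, we get
\[
e^{-5C_1/c}|\pi|-4C_1\ell\le|\rho(\sigma)|\le C_1\ell ,
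\]
where $c$ depends only on $C_1$. This gives \eqref{eq:proper}.

\smallskip\noindent\textit{Step 3: paths stay near geodesics.}
We claim that there is a constant $C_2$ such that, if $\pi$ is a reduced
path in $\Theta$ of length $O(\ell)$, $\sigma$ is a geodesic with the same
ends, and $x$ is a vertex of $\pi$, then
\begin{equation}\label{eq:log}
\dist(x,\sigma)\le C_2\ell\log(2+|\sigma|/\ell).
\end{equation}
Let $D$ be a minimal diagram for $\pi\sigma^{-1}$, and let $U$ be the set
of its relators. Call a window \textit{good} for $U'\subseteq U$ if it is
private in $U'$, not nodal for $\Theta$, and not exceptional for $D$. By
Lemma~\ref{lem:private} there are at least $\gamma\ell|U'|/2$ such windows.

Suppose that a good window $w$ occurs in $r\in U'$, and consider its middle
edge on any face with relator $r$. This edge is inner, so $w^{\pm1}$ is
also read on its other side. Since $D$ is reduced and $w$ is private, one
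of three things happens:
\begin{itemize}
\item the edge lies on a face whose relator is not in $U'$;
\item the edge lies on $\sigma$;
\item the edge lies on $\pi$, and $w^{\pm1}$ is the window of an edge of
$\Theta$.
\end{itemize}
For $U'=U$ this gives $\gamma\ell|U|/2\le v\ell+|\sigma|$.

Starting with $U'=U$, we remove relators from $U'$ in rounds. As long as
$|U'|\ge4v/\gamma$, at least $\gamma\ell|U'|/4$ good windows are not
windows of edges of $\Theta$. We remove all relators which contain such a
window. They make up at least a $\gamma/4$ fraction of $U'$. So after
$t\le C_3\log(2+|\sigma|/\ell)$ rounds, where $C_3$ depends only on $v$ and
$\gamma$, fewer than $N_1=\lceil4v/\gamma\rceil$ relators remain. Every
face whose relator has been removed is joined to $\sigma$ by a chain of at
most $t$ faces. We remove the remaining relators one at a time, using
arbitrary good windows. It follows that every face of $D$ is joined to
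$\sigma$ by a chain of at most $t+N_1$ faces, or to $\pi$ by a chain of at
most $N_1$ faces.

The vertex $x$ divides $\pi$ into two paths $\pi_1$ and $\pi_2$. Let $Y_0$,
$Y_1$ and $Y_2$ be the unions of $\sigma$, $\pi_1$ and $\pi_2$,
respectively, with those of the above chains which end on them. These are
connected subcomplexes which cover $D$ and meet pairwise. Since
$H_1(D)=0$, the Mayer--Vietoris sequence shows that $Y_0\cap(Y_1\cup Y_2)$
is connected. So the three subcomplexes have a common vertex. It lies
within distance $(t+N_1)\ell$ of $\sigma$, and within $N_1\ell$ of vertices
$y_1\in\pi_1$ and $y_2\in\pi_2$. By \eqref{eq:proper}, the part of $\pi$
between $y_1$ and $y_2$, which contains $x$, has length at most
$f(2N_1)\ell$. This proves \eqref{eq:log}.

\smallskip\noindent\textit{Step 4: arbitrary paths.}
Choose an integer $\Lambda$ with
$\Lambda\ell\ge100\big(C_2\ell\log(2+2\Lambda)+\delta\big)$. Let $\pi$ be
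a reduced path in $\Theta$ of any length, starting at $x_0$. Let $x_{i+1}$
be the first vertex of $\pi$ after $x_i$ which is at distance $\Lambda\ell$
from $x_i$. By \eqref{eq:proper}, it is reached within $f(\Lambda)\ell+1$
steps, unless $\pi$ ends earlier. Applying \eqref{eq:log} to the part of
$\pi$ between $x_{i-1}$ and $x_{i+1}$, we get
$(x_{i-1}|x_{i+1})_{x_i}\le C_2\ell\log(2+2\Lambda)$. By (B), the path $\pi$
is at Hausdorff distance $O(\ell)$ from a geodesic with the same ends, and
the distance between its ends tends to infinity with $|\pi|$. The first
statement gives quasiconvexity. The second, applied to the powers of an
element of $G$, gives injectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:thin}]
Let $\psi\colon G\to\Gamma$ be thin. Its conjugates are thin. So are its
restrictions to free factors, because a lift of such a restriction extends
to a lift of $\psi$, and a finitely generated subgroup of a thin subgroup
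is thin. Among the lifts of all conjugates of $\psi$, choose one whose
Stallings graph $\Theta$ has the least number of edges. Folding does not
increase this number. So no labelled graph with fundamental group $G$
which induces a conjugate of $\psi$ has smaller total length.

Call an arc of $\Theta$ \textit{long} if its length is $\gg\ell$. Delete
the interiors of the long arcs, and call the components of what remains
\textit{clusters}. By Lemma~\ref{lem:short}, $\psi$ is injective on the
fundamental group of each cluster $Z$. The lemma also shows that the set
$\widetilde Z$, obtained by drawing in the Cayley graph all paths of $Z$
from a given vertex, is $O(\ell)$-quasiconvex. By minimality, every long
arc is drawn as a geodesic.

Consider a reduced path which runs along a long arc, then inside a cluster
$Z$, and then along a long arc again. Draw it in the Cayley graph together
with the corresponding set $\widetilde Z$. Let $e(t)$ and $e'(t)$ be the two
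arcs, parametrized by length so that $e(0),e'(0)\in\widetilde Z$, and let
$x,x'$ be their middle vertices. Up to the middle vertex we have
\begin{equation}\label{eq:perp}
\dist(e(t),\widetilde Z)=t ,
\end{equation}
and similarly for $e'$. Otherwise we could replace the first $t$ edges of
the arc by a shorter path from $Z$. This amounts to sliding the end of the
arc along $Z$, so it preserves $\psi$ and contradicts minimality.

We claim that
\begin{equation}\label{eq:turn}
(x|x')_{e(0)}=O(\ell).
\end{equation}
If not, a geodesic $[e(0),x']$ follows $e$ for a distance $\gg\ell$. On the
other hand, $e'(0)$ is a point of the quasiconvex set $\widetilde Z$
nearest to $x'$. So this geodesic passes within $O(\ell)$ of $e'(0)$, stays
within $O(\ell)$ of $\widetilde Z$ before that, and follows $e'$ afterwards.
In view of \eqref{eq:perp}, there is a constant $C$ such that
$\dist(e(t),e'(t))\le C\ell$ for all $t=O(\ell)$. Take $t=T\ell$, where $T$
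is an integer larger than $C$ and than the constant $C'$ of
Lemma~\ref{lem:tube}.

If $e$ and $e'$ come from different ends of arcs of $\Theta$, delete the
first $t$ edges of $e'$ and join $e'(t)$ to $e(t)$ by a geodesic word. This
is again a slide, and it decreases the total length, which is impossible.
If they come from the same end, then our path makes a non-trivial reduced
loop in $Z$. So $e'=ge$ for some $g\ne1$ which preserves $\widetilde Z$.
Now Lemma~\ref{lem:tube} gives $\dist(e(t),\widetilde Z)\le C'\ell$,
contrary to \eqref{eq:perp}. This proves \eqref{eq:turn}.

Finally, take any reduced path in $\Theta$, and let $x_1,x_2,\dots$ be the
middle vertices of the long arcs which it crosses. By \eqref{eq:turn}, the
geodesics from $x_i$ to $x_{i-1}$ and to $x_{i+1}$ pass within $O(\ell)$ of
the two ends of the $i$th arc. This arc is a geodesic of length $\gg\ell$.
Hence $(x_{i-1}|x_{i+1})_{x_i}=O(\ell)$ and $\dist(x_i,x_{i+1})\gg\ell$,
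so (B) applies. Therefore every cyclically reduced loop which crosses a
long arc represents an element of infinite order in $\Gamma$. All other
such loops lie in clusters, so $\psi$ is injective. Moreover, for a given
$\ell$, the geodesics $[x_i,x_{i+1}]$ stay at bounded distance from the
image of the universal cover of $\Theta$, and so (B) also gives
quasiconvexity. This contradicts the choice of our sequence of
presentations.
\end{proof}

\section{Proofs of Theorems~\ref{th:rank}, \ref{th:main} and~\ref{th:tri}}

We assume that the conclusions of Theorems~\ref{th:thick}
and~\ref{th:thin} hold. Note also that a.a.s.\ $\Gamma$ is not free, since
its presentation is aspherical and its Euler characteristic is
$1-m+|R|>1$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $H\le\Gamma$ have rank $k\le K$, and let $\psi$ map a free group of rank
$k$ onto $H$. A non-injective lift would have image of rank less than $k$,
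so all lifts of $\psi$ are injective. If one of them has thick image, then
$H\supseteq\Gamma^+$ by Theorem~\ref{th:thick}. Otherwise $\psi$ is thin,
and $H$ is free and quasiconvex by Theorem~\ref{th:thin}. This proves (i).

For (ii), lift a generating $K$-tuple to $F$ so that the subgroup it
generates has the least possible rank $k$. After Nielsen transformations
the tuple has the form $(g_1,\dots,g_k,1,\dots,1)$, and all lifts of the
homomorphism $\psi$ defined by $g_1,\dots,g_k$ are injective. As $\Gamma$ is
not free, Theorem~\ref{th:thin} shows that some lift has thick image. By
Lemma~\ref{lem:gap}, its graph contains a connected thick subgraph with at
most $b$ edges. Conjugating a generating tuple does not change its Nielsen
class, so we may assume that the base vertex lies in this subgraph. The
fundamental group of the subgraph is a free factor, with a basis of words
of length at most $2b$. So we may further assume that the tuple contains
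these words. They generate a subgroup containing $\Gamma^+$, and can
therefore be used to reduce each of the other entries to $1$ or $a_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}]
Take $K=m$, and note that $2\le\kappa\le m$. The subgroup
$\langle a_1,\dots,a_\kappa\rangle$ has growth rate $2\kappa-1\ge q^{1-d}$.
Its image contains $\Gamma^+$ and $a_1$, so it is all of $\Gamma$.

On the other hand, fix a spanning tree in a graph of rank $k\ge1$. A
reduced path of length $n$ is determined by its ends and by its edges
outside the tree, and these edges form a reduced word of length at most
$n$ in $k$ letters. So the growth rate is at most $2k-1$, and every subgroup
of $F$ of rank $k<\kappa$ is thin. As in the proof of
Theorem~\ref{th:main}(i), it follows that every subgroup of $\Gamma$ of
rank less than $\kappa$ is free. In particular, it is not equal
to~$\Gamma$.
\end{proof}

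\begin{proof}[Proof of Theorem~\ref{th:tri}]
For fixed $j$, the expected number of sets of $j$ relators which involve
at most $(3+\eps)j/2$ generators is $O(n^{-\eps j/2})$. So for fixed $N$,
a.a.s.\ in every set of $j\le N$ relators at least $\eps j$ generators occur
exactly once. Moreover, a.a.s.\ $\Gamma(n,p)$ satisfies a linear
isoperimetric inequality and is hyperbolic, with constants depending only
on $\eps$ (see \cite{Z,O04} and \cite[Section~3]{AFL}).

Now repeat the deterministic part of Section~3 with $n\to\infty$, $\ell=3$,
$W=1$ and $\gamma=\eps/3$, regarding all graphs as thin. Windows are single
letters and every edge is inner. No window is nodal or exceptional, and
none has to be forbidden, so the above property replaces
Lemma~\ref{lem:private}. The only other place where $\ell$ had to be large
is the end of Step~2 of Lemma~\ref{lem:short}. There, up to renaming the
generators, the relabelled graph now ranges over a finite set depending on
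$v$ and $C$. Each of these graphs defines an injective homomorphism of free
groups, which is a quasi-isometric embedding, and \eqref{eq:proper} follows.
Thus a homomorphism from a free group of rank at most $K$ is injective
whenever all its lifts are. We conclude as in the proof of
Theorem~\ref{th:main}(i).
\end{proof}

We end with two questions which our argument leaves open. It gives no
estimate of how fast $K$ may grow with $\ell$ in Theorem~\ref{th:main}.
Some restriction is necessary, since $\Gamma$ contains surface subgroups,
as shown by Calegari and Walker~\cite{CW}. Nor does it locate the drop of
the rank from $k+1$ to $k$ more precisely than at
$(q/(2k-1))^{\ell+o(\ell)}$ relators. It would be interesting to know
whether these thresholds are sharp in the sense of~\cite{AFL}.

\end{document}
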